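\documentclass[12pt,reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\E{\mathcal{E}}
\newcommand\Ex{\mathbb{E}}
\newcommand\h{\mathfrak{h}}
\newcommand\ev[2]{\langle#1,#2\rangle}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\sgn{sgn}

\begin{document}

\title[Sharp uncertainty principles]{Sharp uncertainty principles for time-frequency decay with arbitrary convex weights}
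\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension and for every pair of convex weights $\Phi,\Psi$, we determine the critical value of $ab$ for the existence of a nonzero $f\in L^2(\R^d)$ with
\[ |f(x)|\lesssim e^{-\Phi(ax)} \quad\text{and}\quad |\widehat f(\xi)|\lesssim e^{-\Psi(b\xi)} . \]
It is the best constant in an inequality for the vector-valued Hilbert transform. This gives the sharp form of the theorems of Hardy and Morgan for arbitrary norms, and ties their dependence on the dimension to the UMD property. The results follow from a structure theorem: up to logarithmic errors, Heisenberg's inequality is the only restriction on the exponential moments of a function in phase space.
\end{abstract}

\maketitle

\section{Introduction}

One of the oldest questions about the uncertainty principle asks how fast a nonzero function $f\in L^2(\R^d)$ and its Fourier transform
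\[ \widehat f(\xi)=(2\pi)^{-\frac d2}\int_{\R^d}f(x)e^{-i\ev x\xi}\,dx \]
can decay together. Given weights $\Phi$ and $\Psi$, one wants to know for which $a,b>0$ the bounds
\begin{equation}\label{eq:Decay}
|f(x)|\lesssim e^{-\Phi(ax)}\quad\text{and}\quad|\widehat f(\xi)|\lesssim e^{-\Psi(b\xi)}
\end{equation}
have a nonzero solution. By dilation, only the product $ab$ matters. We call the supremum of the possible products the \emph{threshold} of $(\Phi,\Psi)$.

For $d=1$, $\Phi(x)=|x|^p/p$ and $\Psi(\xi)=|\xi|^q/q$, where $1<p<\infty$ and $1/p+1/q=1$, the threshold is
\begin{equation}\label{eq:Morgan}
\mathfrak m_p=\left|\cos\frac{\pi\rho}2\right|^{1/\rho},\qquad\rho=\min\{p,q\}.
\end{equation}
This was found by Hardy \cite{Hardy} for $p=2$ and by Morgan \cite{Morgan} for $p\ne2$. A uniqueness theorem that involves no particular weight is due to Beurling, and its proof was published by H\"ormander \cite{H-Beurling}. Bonami, Demange, and Jaming \cite{BDJ} extended it as follows.

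\begin{theorem}\label{t:BDJ}
Suppose that $f\in L^2(\R^d)$ satisfies, for some $N\ge0$,
\[ \iint_{\R^{2d}}\frac{|f(x)|\,|\widehat f(\xi)|}{(1+|x|+|\xi|)^N}\,e^{|\ev x\xi|}\,dx\,d\xi<\infty . \]
Then $f(x)=P(x)e^{-\frac12\ev{Ax}x}$, where $P$ is a polynomial and $A$ is a real symmetric positive definite matrix.
\end{theorem}

By Young's inequality, the threshold of a pair of conjugate convex weights is therefore at most $1$. Formula \eqref{eq:Morgan} shows that this need not be its true value. Sedletski\u{\i} \cite{Sed} extended Morgan's theorem to regularly varying weights. Recently Neyt \cite{Neyt} proved that the threshold is positive and finite for a large class of radial weights and estimated it from both sides. He left open its exact value outside the regularly varying case.

In several variables, Neyt, Toft, and Vindas \cite{NTV}, whose paper is our starting point, treated arbitrary pairs of positive definite quadratic forms as well as coordinate-wise Gaussian bounds. They also described the nearly critical functions through their Hermite coefficients. Necessary conditions for non-Euclidean norms, and for convex bounds on the Wigner distribution, are discussed in \cite{dG,dGL}. As far as we know, every threshold determined so far in several variables is that of a one-dimensional problem.

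Our aim is to find the threshold for all convex weights in all dimensions. It turns out that, in general, it is decided neither by one-dimensional obstructions nor by Gaussians.

A \emph{convex weight} is an even convex function $\Phi:\R^d\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi(x)/|x|\to\infty$ as $|x|\to\infty$. Its conjugate $\Phi^*(\eta)=\sup_x[\ev\eta x-\Phi(x)]$ is again a convex weight. Let $\T$ be the circle with normalized Lebesgue measure, and let $H$ be the Hilbert transform on $\T$, that is, the multiplier $-i\sgn n$. A \emph{step function} is a function that is constant on each arc of a finite partition of $\T$.

\begin{theorem}\label{t:Threshold}
Let $\Phi,\Psi$ be convex weights on $\R^d$. Let $\tau$ be the supremum of those $t\ge0$ for which there is a constant $C$ such that
\begin{equation}\label{eq:Hilbert}
\int_{\{y=0\}}\Phi(tHy)\le\int_\T\Psi^*(y)+C\qquad\text{for all step functions }y:\T\to\R^d.
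\end{equation}
\begin{itemize}
\item[$(i)$] If $ab>\tau$, then $f=0$ is the only solution of \eqref{eq:Decay}.
\item[$(ii)$] If $ab<\tau$, then the solutions of \eqref{eq:Decay} are dense in $L^2(\R^d)$.
\end{itemize}
\end{theorem}

For powers of norms we also settle the critical case, with the polynomial factors that Hardy already allowed. Let $X$ and $Y$ denote $\R^d$ equipped with two norms, and let $X^*$ be the dual of $X$. We write $\h_p(X,Y)$ for the least constant $\h$ such that
\[ \int_{\{y=0\}}\|Hy\|_Y^p\le\h^p\int_\T\|y\|_X^p\qquad\text{for all step functions }y:\T\to\R^d, \]
and we put $\h_p(X)=\h_p(X,X)$.

\begin{theorem}\label{t:Norms}
Let $1<p<\infty$, $1/p+1/q=1$, and $a,b>0$. There exist a nonzero $f\in L^2(\R^d)$ and $N\ge0$ such that
\begin{equation}\label{eq:Norms}
|f(x)|\lesssim(1+|x|)^Ne^{-\frac1p\|ax\|_Y^p}\quad\text{and}\quad|\widehat f(\xi)|\lesssim(1+|\xi|)^Ne^{-\frac1q\|b\xi\|_{X^*}^q}
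\end{equation}
if and only if $ab\,\h_p(X,Y)\le1$.
\end{theorem}

The case $X=Y$ is that of conjugate weights. Here the threshold reflects the geometry of the normed space.

\begin{theorem}\label{t:Geometry}
Let $1<p<\infty$.
\begin{itemize}
\item[$(i)$] A real Banach space has the UMD property if and only if the thresholds $1/\h_p(X)$ of its finite-dimensional subspaces $X$ are bounded away from zero.
\item[$(ii)$] If $r$ lies between $p$ and $2$, then $1/\h_p(\ell^r_d)=\mathfrak m_p$ for every $d$.
\item[$(iii)$] $\h_2(\ell^1_d)=\h_2(\ell^\infty_d)\sim\frac2\pi\log d$ as $d\to\infty$.
\item[$(iv)$] If $X$ is not a Hilbert space, then $1<\h_2(X)<\gamma(X)$, where $\gamma(X)$ is the Banach--Mazur distance from $X$ to $\ell^2_d$.
\end{itemize}
\end{theorem}

For $p=2$ and $X=Y$, Gaussian solutions of \eqref{eq:Norms} exist exactly when $ab\le1/\gamma(X)$; see Remark \ref{r:Gauss}. Part $(iv)$ thus says that for a non-Euclidean norm the Beurling--H\"ormander bound is never sharp and Gaussians are never extremal. As an example, consider
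\[ |f(x)|\lesssim e^{-\frac{a^2}2\max_j|x_j|^2}\quad\text{and}\quad|\widehat f(\xi)|\lesssim e^{-\frac{b^2}2(|\xi_1|+\dots+|\xi_d|)^2}. \]
Theorem \ref{t:BDJ} excludes $ab\geq1$, and Gaussians reach $ab=d^{-1/2}$. The true threshold is asymptotic to $\pi/(2\log d)$.

These theorems come from a description of all the ways in which a function can decay in phase space. For $v=(\eta,y)\in\R^{2d}$, consider the self-adjoint operator $R(v)=\ev\eta x-i\ev y\nabla$. For $0\ne f\in L^2(\R^d)$, put
\[ \Lambda_f(v)=\log\|e^{R(v)}f\|_{L^2}\in(-\infty,\infty], \]
with the value $\infty$ when $f$ is not in the domain of $e^{R(v)}$. In particular,
\[ \Lambda_f(\eta,0)=\log\|e^{\ev\eta\cdot}f\|_{L^2}\quad\text{and}\quad\Lambda_f(0,y)=\log\|e^{\ev y\cdot}\widehat f\|_{L^2}. \]
On other Lagrangian subspaces, $\Lambda_f$ records in the same way the decay of the partial and fractional Fourier transforms of $f$. Let $\sigma((\eta,y),(\eta',y'))=\ev\eta{y'}-\ev y{\eta'}$. We call a continuous $L:\R^{2d}\to\R$ a \emph{Heisenberg function} if, in the sense of distributions,
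\begin{equation}\label{eq:Heisenberg}
\partial_w^2L+\partial_{w'}^2L\ge2\sigma(w,w'),\qquad w,w'\in\R^{2d}.
\end{equation}
For $L=\Lambda_f$, this condition at the origin is Heisenberg's inequality for the variances of $R(w)$ and $R(w')$. For $d=1$ and smooth $L$, it means that $L$ is convex and $\det L''\ge1$.

\begin{theorem}\label{t:Structure}
~
\begin{itemize}
\item[$(i)$] If $0\ne f\in L^2(\R^d)$ and $\Lambda_f$ is finite everywhere, then $\Lambda_f$ is a Heisenberg function.
\item[$(ii)$] For every Heisenberg function $L$ there is a nonzero $f\in L^2(\R^d)$ such that
\[ |\Lambda_f(v)-L(v)|\lesssim\log\Big(2+|v|+\max_{|w-v|\le1}|L(w)|\Big),\qquad v\in\R^{2d}. \]
\end{itemize}
\end{theorem}

Further consequences are an existence criterion for general phase-space bounds (Theorem \ref{t:General}), a sharp Hardy theorem for the Wigner distribution with an arbitrary norm (Corollary \ref{c:Wigner}), and the optimal exponential decay rate of Hermite coefficients (Corollary \ref{c:Hermite}). One of the two weights in Theorem \ref{t:Threshold} may also be a non-convex radial weight (Proposition \ref{p:Nonconvex}), which covers the pairs in the main uncertainty principle of \cite{Neyt}. We do not determine the threshold when neither weight is convex, and we do not classify the solutions at the threshold.

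We briefly describe the proofs and the earlier ideas behind them. Condition \eqref{eq:Heisenberg} is a plurisubharmonicity condition on the complexified phase space. Poletsky's theorem on analytic discs \cite{Pol} therefore computes the largest Heisenberg function below a given bound, and this is where the Hilbert transform enters. To construct $f$ from $L$, we use a Legendre transform, in the spirit of Kiselman's minimum principle \cite{Kis}. It turns $L$ into a plurisubharmonic function on $\C^d$ whose gradient is Lipschitz, however irregular $L$ may be. H\"ormander's $L^2$ estimates then produce the Bargmann transform of $f$.

The Bargmann transform is also the main tool of \cite{Dem,NTV}, and convexity of weighted norms is central to \cite{CEKPV}. The duality between subharmonic functions and inequalities for the Hilbert transform is well known; see \cite{Gam,HKV}. So are criteria in terms of Jensen measures for a weighted space of entire functions to be nontrivial \cite{Kha}.

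The paper is organized as follows. Section \ref{sec:Heisenberg} studies Heisenberg functions and computes their envelopes. Section \ref{sec:General} contains the proofs of Theorems \ref{t:Threshold}, \ref{t:Norms}, and \ref{t:Structure}, together with their variants. Section \ref{sec:Norms} is devoted to Theorem \ref{t:Geometry} and to an application to indefinite quadratic forms.

\section{Heisenberg functions and their associated envelopes}\label{sec:Heisenberg}

We identify $(\eta,y)\in\R^{2d}$ with $\eta+iy\in\C^d$. On $\C^d$, the bracket $\ev zw=\sum z_jw_j$ is bilinear, and $z\cdot w=\re\ev{\bar z}w$ is the Euclidean inner product. Thus $\sigma(z,w)=(iz)\cdot w$. We abbreviate plurisubharmonic to psh.

Taking $w'=0$ in \eqref{eq:Heisenberg} shows that Heisenberg functions are convex. Their class is preserved by mollification, by locally uniform limits, and by the rescalings $L\mapsto s^{-2}L(s\,\cdot)$.

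\subsection{The complex form of Heisenberg's inequality}

For a function $L$ on $\C^d$, we set
\[ \widetilde L(z,\zeta)=L(\bar z+\zeta)+\tfrac12(|z|^2-|\zeta|^2),\qquad(z,\zeta)\in\C^{2d}. \]

\begin{lemma}\label{l:psh}
Let $L:\C^d\to[-\infty,\infty)$ be not identically $-\infty$. Then $L$ is a Heisenberg function if and only if $\widetilde L$ is psh.
\end{lemma}

\begin{proof}
To a direction $(z',\zeta')$ we associate $w=\bar z'+\zeta'$ and $w'=i(\zeta'-\bar z')$. Every pair $(w,w')$ arises in this way. We have $\sigma(w,w')=|\zeta'|^2-|z'|^2$ and
\[ \overline{\lambda z'}+\lambda\zeta'=(\re\lambda)w+(\im\lambda)w',\qquad\lambda\in\C. \]
For smooth $L$, the Laplacian of $\lambda\mapsto\widetilde L(z+\lambda z',\zeta+\lambda\zeta')$ is therefore $\partial_w^2L+\partial_{w'}^2L-2\sigma(w,w')$. By mollification, the equivalence follows for continuous $L$.

It remains to see that $L$ is finite and continuous when $\widetilde L$ is psh. The directions with $w'=0$ show that $\lambda\mapsto L(v+(\re\lambda)w)$ is subharmonic or identically $-\infty$. Hence, on each real line, $L$ is either finite and convex or identically $-\infty$. If $L$ took the value $-\infty$ at one point, it would do so on every line through that point. So $L$ is finite and convex, and thus continuous.
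\end{proof}

\subsection{The largest Heisenberg minorant}

For $v=(\eta,y)\in L^2(\T;\R^{2d})$, let
\[ \E(v)=\int_\T\ev\eta{Hy}. \]
Composing $v$ with a reflection of $\T$ changes the sign of $\E(v)$. Since $H$ is antisymmetric and $iH$ is the multiplier $\sgn n$,
\begin{equation}\label{eq:Parseval}
\E(v)=-\frac12\int_\T(iHv)\cdot v=-\frac12\sum_{n\in\Z}\sgn(n)\,|\widehat v(n)|^2 .
\end{equation}

\begin{definition}
A function $\Omega:\R^{2d}\to(-\infty,\infty]$ is \emph{admissible} if the convex hull of $\{\Omega<\infty\}$ is $\R^{2d}$. Its \emph{envelope} is
\[ \Omega^\flat(v_0)=\inf\left\{\int_\T\Omega(v)+\E(v)\ \middle|\ v:\T\to\R^{2d}\text{ is a step function with mean }v_0\right\}. \]
We also write $\Omega_c(v)$ for the infimum of $\sum p_j\Omega(v_j)$ over all finite convex combinations $v=\sum p_jv_j$.
\end{definition}

For admissible $\Omega$, the function $\Omega_c$ is convex and never equals $\infty$. It is thus either finite and continuous or identically $-\infty$.

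By an \emph{analytic disc} we mean a holomorphic map $g$ from a neighborhood of the closed unit disc to $\C^n$. We shall use Poletsky's theorem \cite{Pol}: if $U:\C^n\to\R$ is upper semicontinuous, then
\begin{equation}\label{eq:Poletsky}
z\mapsto\inf\left\{\int_\T U\circ g\ \middle|\ g\text{ is an analytic disc with }g(0)=z\right\}
\end{equation}
is the largest psh function below $U$, the constant $-\infty$ being allowed.

\begin{proposition}\label{p:Envelope}
Let $\Omega$ be admissible. Then $\Omega^\flat=(\Omega_c)^\flat$. Either $\Omega^\flat\equiv-\infty$ and there is no Heisenberg function below $\Omega$, or $\Omega^\flat$ is the largest Heisenberg function below $\Omega$.
\end{proposition}

\begin{proof}
Clearly $(\Omega_c)^\flat\le\Omega^\flat$. Let $v$ be a step function with the value $w$ on an arc $I$, and let $w=\sum p_jw_j$ be a convex combination. Choose a step function on $I$ that is symmetric about the midpoint and equals $w_j$ on a proportion $p_j$ of $I$. Let $v_n$ consist of $n$ compressed copies of it on $I$, and let $v_n=v$ elsewhere.

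The difference $v_n-v$ has mean zero and tends weakly to zero in $L^2$. It is invariant under a reflection, so $\E(v_n-v)=0$. Hence $\E(v_n)\to\E(v)$, while $\int_I\Omega(v_n)=|I|\sum p_j\Omega(w_j)$. Treating the finitely many arcs of $v$ one after another, we get $\Omega^\flat\le(\Omega_c)^\flat$.

A convex function lies below $\Omega$ if and only if it lies below $\Omega_c$. The proof is therefore complete if $\Omega_c\equiv-\infty$, and otherwise we may assume that $\Omega=\Omega_c$ is continuous. Every bounded measurable function on $\T$ is a bounded a.e.\ limit of step functions with the same mean, and also of trigonometric polynomials with the same mean. So the infimum defining $\Omega^\flat$ does not change if it is taken over bounded measurable functions, or over trigonometric polynomials.

Let $g=(z,\zeta)$ be an analytic disc in $\C^{2d}$, and put $v=\bar z+\zeta$ on $\T$. The mean of $v$ is $v_0=\overline{z(0)}+\zeta(0)$, and \eqref{eq:Parseval} gives
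\[ \int_\T\widetilde\Omega\circ g=\int_\T\Omega(v)+\E(v)+\tfrac12\big(|z(0)|^2-|\zeta(0)|^2\big). \]
For a fixed center $g(0)$, every trigonometric polynomial with mean $v_0$ occurs as such a $v$. Thus the function \eqref{eq:Poletsky} for $U=\widetilde\Omega$ equals $\widetilde{\Omega^\flat}$. Poletsky's theorem and Lemma \ref{l:psh} finish the proof.
\end{proof}

In particular, a Heisenberg function $L$ equals $L^\flat$. That is,
\begin{equation}\label{eq:Submean}
L(v_0)\le\int_\T L(v)+\E(v)\qquad\text{for every step function $v$ with mean }v_0 .
\end{equation}

\subsection{Pairs of convex weights}

Given convex weights $\Phi,\Psi$ and $t>0$, we define an admissible function by
\begin{equation}\label{eq:Omegat}
\Omega_t(\eta,0)=\Phi^*(\eta/t),\qquad\Omega_t(0,y)=\Psi^*(y),\qquad\Omega_t=\infty\text{ elsewhere}.
\end{equation}

\begin{lemma}\label{l:Pairs}
We have
\[ \inf_{\R^{2d}}\Omega_t^\flat=\Omega_t^\flat(0)=\inf_y\left[\int_\T\Psi^*(y)-\int_{\{y=0\}}\Phi(tHy)\right], \]
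where $y$ runs over the step functions. Hence there is a Heisenberg function below $\Omega_t$ if and only if \eqref{eq:Hilbert} holds for some $C$.
\end{lemma}

\begin{proof}
The function $\Omega_t^\flat$ is even and convex, or identically $-\infty$. This gives the first equality. Thus $\Omega_t^\flat(0)$ is the infimum of
\[ \int_\T\Psi^*(y)+\int_{\{y=0\}}\big[\Phi^*(\eta/t)+\ev\eta{Hy}\big] \]
over all step functions $\eta,y$ with disjoint supports and arbitrary means. The pointwise minimum over $\eta$ of the last bracket is $-\Phi(tHy)$. As $Hy$ is continuous off a finite set, step functions $\eta$ approach this minimum uniformly outside any union of small arcs around that set. We take $\eta=0$ on those arcs and let them shrink.
\end{proof}

\begin{lemma}\label{l:Power}
Let $\Phi=\frac1p\|\cdot\|_Y^p$ and $\Psi=\frac1q\|\cdot\|_{X^*}^q$. Then \eqref{eq:Hilbert} holds for some $C$ if and only if $t\,\h_p(X,Y)\le1$, and in that case $\Omega_t^\flat(0)=0$. Moreover,
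\begin{equation}\label{eq:Compare}
\tfrac12\|H\|_{L^p(\T;X)\to L^p(\T;Y)}\le\h_p(X,Y)\le\|H\|_{L^p(\T;X)\to L^p(\T;Y)} .
\end{equation}
\end{lemma}

\begin{proof}
Here $\Psi^*=\frac1p\|\cdot\|_X^p$. Multiplying $y$ by large numbers removes the constant $C$ from \eqref{eq:Hilbert}, and the first assertions follow. The upper bound in \eqref{eq:Compare} is trivial, and clearly $\h_p(X,Y)>0$.

Let $t=1/\h_p(X,Y)$. We have $(\Omega_t)_c(\eta/2,y/2)\le\frac12\Phi^*(\eta/t)+\frac12\Psi^*(y)$. By Proposition \ref{p:Envelope} and Lemma \ref{l:Pairs}, the envelope of $(\Omega_t)_c$ is nonnegative. Hence
\[ \int_\T\big[\Phi^*(\eta/t)+\Psi^*(y)+\tfrac12\ev\eta{Hy}\big]\ge0 \]
for all step functions $\eta,y$. Minimizing over $\eta$ gives $\int_\T\Phi(tHy/2)\le\int_\T\Psi^*(y)$, which is the lower bound.
\end{proof}

\section{Sharp uncertainty principles for general time-frequency decay}\label{sec:General}

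Before proving the main theorems, we state the variants announced in the Introduction. We say that $\Omega:\R^{2d}\to(-\infty,\infty]$ is \emph{of polynomial type} if it is bounded above by a polynomial on $2d$ lines through the origin that span $\R^{2d}$. Such a function is admissible, and every finite convex function below it has polynomial growth.

\begin{theorem}\label{t:General}
For $\Omega$ of polynomial type, the following are equivalent:
\begin{itemize}
\item[$(i)$] There exist a nonzero $f\in L^2(\R^d)$ and $N\ge0$ such that
\begin{equation}\label{eq:General}
\|e^{R(v)}f\|_{L^2}\lesssim(1+|v|)^Ne^{\Omega(v)},\qquad v\in\R^{2d}.
\end{equation}
\item[$(ii)$] There is a $C\ge0$ such that every step function $v:\T\to\R^{2d}$ with mean zero satisfies
\[ |\E(v)|\le\int_\T\big[\Omega(v)+C\log(2+|v|)\big]. \]
\end{itemize}
If $\Omega$ is positively homogeneous of degree $2$, one may take $C=0$ in $(ii)$.
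\end{theorem}

Our first application concerns the Wigner distribution
\[ Wf(x,\xi)=\pi^{-d}\int_{\R^d}f(x+s)\overline{f(x-s)}e^{-2i\ev s\xi}\,ds . \]

\begin{corollary}\label{c:Wigner}
Let $\|\cdot\|$ be a norm on $\R^{2d}$, with dual norm $\|\cdot\|_*$. There exist a nonzero $f\in L^2(\R^d)$ and $N\ge0$ with $|Wf(z)|\lesssim(1+|z|)^Ne^{-\|z\|^2}$ if and only if $2|\E(v)|\le\int_\T\|v\|_*^2$ for all step functions $v$ with mean zero.
\end{corollary}

The second is a quantitative uncertainty principle of the kind studied in \cite{NTV}. We write $h_\alpha$ for the Hermite functions.

\begin{corollary}\label{c:Hermite}
Let $\Omega$ be of polynomial type and positively homogeneous of degree $2$, and suppose that the conditions of Theorem \ref{t:General} hold. Put $\kappa=2\max_{|v|=1}\Omega^\flat(v)$. Then $\kappa\ge1$, and every $f$ that satisfies \eqref{eq:General} for some $N$ has
\[ \limsup_{|\alpha|\to\infty}|(f,h_\alpha)_{L^2}|^{1/|\alpha|}\le\Big(\frac{\kappa-1}{\kappa+1}\Big)^{1/2}. \]
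Equality holds for some such $f$.
\end{corollary}

We will see in the proof of Theorem \ref{t:Norms} that the bounds \eqref{eq:Norms} are equivalent to a bound of the form \eqref{eq:General}. So Corollary \ref{c:Hermite} applies to \eqref{eq:Norms} with $p=2$ and any two norms. This includes coordinate-wise Gaussian decay.

Finally, convexity may be dropped on one side.

\begin{proposition}\label{p:Nonconvex}
Let $\Psi$ be a convex weight. Let $\Phi(x)=\omega(|x|)$, where $\omega:[0,\infty)\to[0,\infty)$ is continuous, nondecreasing, and of at most polynomial growth. Then Theorem \ref{t:Threshold} remains true, provided that \eqref{eq:Hilbert} is only required when $|\int_\T y|\le1$.
\end{proposition}

\subsection{The Bargmann transform}

Let $\phi(x)=\pi^{-d/4}e^{-|x|^2/2}$ and
\[ Vf(x,\xi)=(2\pi)^{-\frac d2}\int_{\R^d}f(s)\phi(s-x)e^{-i\ev s\xi}\,ds . \]
We use the Bargmann transform in the normalization
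\begin{equation}\label{eq:Bargmann}
F(z)=(2\pi)^{-\frac d2}\sum_\alpha\overline{(f,h_\alpha)}_{L^2}\,\frac{z^\alpha}{\sqrt{2^{|\alpha|}\alpha!}} .
\end{equation}
The map $f\mapsto F$ is a bijection from $L^2(\R^d)$ onto the space of entire functions with $\int|F(z)|^2e^{-|z|^2/2}dz<\infty$, and $|Vf(z)|=|F(z)|e^{-|z|^2/4}$; see \cite{Bar} and \cite[Section 3.4]{Gro}.

\begin{lemma}\label{l:Moments}
For $0\ne f\in L^2(\R^d)$ and $v\in\C^d$,
\begin{equation}\label{eq:Moments}
e^{2\Lambda_f(v)}=e^{-|v|^2}\int_{\C^d}|Vf(z)|^2e^{2v\cdot z}\,dz=e^{|v|^2}\int_{\C^d}|F(z)|^2e^{-\frac12|z-2v|^2}\,dz .
\end{equation}
In particular, the set $\{\Lambda_f<\infty\}$ is convex, and $\Lambda_f$ is continuous if it is finite everywhere.
\end{lemma}

\begin{proof}
For $v=(\eta,y)$ we have $e^{iR(v)}f(s)=e^{i\ev\eta{s+y/2}}f(s+y)$. Plancherel's identity in $\xi$, followed by a Gaussian integration in $x$, gives
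\begin{align*}
\int|Vf(z)|^2e^{iv\cdot z}\,dz&=\iint f(s+y)\overline{f(s)}\,\phi(s+y-x)\phi(s-x)e^{i\ev\eta x}\,ds\,dx\\
&=e^{-\frac14|v|^2}(e^{iR(v)}f,f)_{L^2}.
\end{align*}
We apply this to all real multiples of $v$. It follows that the image of the measure $|Vf(z)|^2dz$ under $z\mapsto v\cdot z$ is the convolution of the spectral measure of $R(v)$ at $f$ with a centered Gaussian of variance $|v|^2/2$. Integrating $r\mapsto e^{2r}$ against both measures yields \eqref{eq:Moments}. By H\"older's inequality, $\Lambda_f+\frac12|\cdot|^2$ is convex, which gives the last assertions.
\end{proof}

\begin{lemma}\label{l:Pointwise}
Suppose that $\Lambda_f$ is finite everywhere. For $r>0$ and $x,\xi,\eta,y\in\R^d$,
\begin{align*}
|f(x)|&\le C_d\,r^{-\frac d2}\exp\Big[-\ev\eta x+\max_{|y'|\le r}\Lambda_f(\eta,y')\Big],\\
|\widehat f(\xi)|&\le C_d\,r^{-\frac d2}\exp\Big[-\ev y\xi+\max_{|\eta'|\le r}\Lambda_f(\eta',y)\Big].
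\end{align*}
\end{lemma}

\begin{proof}
Let $g=e^{\ev\eta\cdot}f\in L^2$. Then $Vg(x,\xi)=e^{\ev\eta x+|\eta|^2/2}Vf(x+\eta,\xi)$, so $\Lambda_g(0,y')=\Lambda_f(\eta,y')$ by \eqref{eq:Moments}. By the Cauchy--Schwarz inequality,
\[ \|g\|_{L^\infty}\le\|\widehat g\|_{L^1}\le r^{-\frac d2}C_d'\,\big\|e^{r\max_j|\xi_j|}\widehat g\big\|_{L^2}\le C_d\,r^{-\frac d2}\max_{j,\pm}e^{\Lambda_g(0,\pm re_j)} . \]
This is the first bound. The second follows from it, since $|V\widehat f(\xi,-x)|=|Vf(x,\xi)|$ and hence $\Lambda_{\widehat f}(y,-\eta)=\Lambda_f(\eta,y)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:Structure}}

\begin{proof}[Proof of Theorem \ref{t:Structure}$(i)$]
For $z,\zeta\in\C^d$, let
\[ G(z,\zeta)=\frac12\log\int_{\C^d}\big|F(w+2\zeta)e^{\ev zw}\big|^2e^{-\frac12|w|^2}\,dw . \]
Replacing $w$ by $w-2\zeta$ and using \eqref{eq:Moments}, we find
\[ G(z,\zeta)=\Lambda_f(\bar z+\zeta)+\tfrac12|\bar z+\zeta|^2-2\bar z\cdot\zeta-|\zeta|^2=\widetilde{\Lambda_f}(z,\zeta)-\re\ev z\zeta . \]
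In particular, $G$ is continuous. If the integral is restricted to a ball, we get the logarithm of the norm of a holomorphic map into a Hilbert space, which is psh. Letting the ball increase, we see that $G$ is psh. Hence so is $\widetilde{\Lambda_f}$, and Lemma \ref{l:psh} applies.
\end{proof}

For the converse we need entire functions of prescribed size. We use H\"ormander's theorem \cite[Theorem 4.4.2]{H-book}: if $\varphi$ is psh on $\C^d$ and $g$ is a $\bar\partial$-closed $(0,1)$-form with $\int|g|^2e^{-\varphi}<\infty$, then $\bar\partial u=g$ has a solution with
\[ \int|u|^2e^{-\varphi}(1+|z|^2)^{-2}\le\int|g|^2e^{-\varphi}. \]

\begin{lemma}\label{l:Entire}
Let $\psi\in C^1(\C^d)$ be psh with Lipschitz gradient. There exist an entire function $F$ and $N\ge0$ such that, for $z\in\C^d$,
\[ |F(z)|\lesssim(1+|z|)^Ne^{\psi(z)}\quad\text{and}\quad\int_{B(z,1+\sqrt d)}|F|^2e^{-2\psi}\gtrsim(1+|z|)^{-N}. \]
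\end{lemma}

\begin{proof}
For $k\in\C^d$, let $\ell_k$ be a complex affine function whose real part is the first order Taylor polynomial of $\psi$ at $k$. Then $|\psi-\re\ell_k|\le C$ on $B(k,1)$. Here and below, the constants are independent of $k$. The mean value inequality for $Ge^{-\ell_k}$ shows that every entire $G$ satisfies
\begin{equation}\label{eq:MeanValue}
|G(k)|^2e^{-2\psi(k)}\le C\int_{B(k,1)}|G|^2e^{-2\psi}.
\end{equation}

Fix $\chi\in C_c^\infty(B(0,1))$ with $\chi=1$ on $B(0,\frac12)$. We apply H\"ormander's theorem, with the origin moved to $k$, to $g=e^{\ell_k}\bar\partial\chi(\cdot-k)$ and $\varphi=2\psi+2d\log|\cdot-k|$. It gives a solution of $\bar\partial u=g$ with
\[ \int|u(z)|^2e^{-2\psi(z)}|z-k|^{-2d}(1+|z-k|^2)^{-2}\,dz\le C. \]
Since $u$ is holomorphic near $k$ and $|z-k|^{-2d}$ is not integrable there, $u(k)=0$. The function $F_k=\chi(\cdot-k)e^{\ell_k}-u$ is entire, and \eqref{eq:MeanValue} gives
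\[ |F_k(k)|=e^{\psi(k)},\qquad|F_k(z)|\le C(1+|z-k|)^{d+2}e^{\psi(z)}. \]

Now let $c_k$, $k\in\Z^{2d}$, be independent random variables, with $c_k$ uniformly distributed in the centered disc of radius $\rho_k=(1+|k|)^{-3d-3}$. For every outcome, $F=\sum_kc_kF_k$ converges locally uniformly and $|F(z)|\lesssim(1+|z|)^{d+2}e^{\psi(z)}$. Conditioning on the other coefficients, we see that the event $|F(k)|e^{-\psi(k)}<\delta\rho_k^2$ has probability at most $\delta^2\rho_k^2$. For small $\delta>0$, some outcome avoids all these events. Every $z$ lies within distance $\sqrt d$ of $\Z^{2d}$, so the lower bound follows from \eqref{eq:MeanValue}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Structure}$(ii)$]
Put
\[ K(v)=L(v)+\tfrac12|v|^2,\qquad K^*(z)=\sup_v[v\cdot z-K(v)],\qquad\psi(z)=\tfrac14|z|^2-K^*(z). \]
Because $L$ is convex, $K^*$ is a finite convex function with $1$-Lipschitz gradient.

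We claim that $\psi$ is psh. Suppose first that $L$ is smooth. Then $\nabla K$ is a diffeomorphism of $\R^{2d}$, and the Hessian of $K^*$ at $z=\nabla K(v)$ is $(I+L''(v))^{-1}$. In other words,
\[ \partial_e^2K^*(z)=\max_w\big[2e\cdot w-|w|^2-\partial_w^2L(v)\big],\qquad e\in\C^d. \]
Now $(ie)\cdot w'=e\cdot(-iw')$ and $|w-iw'|^2=|w|^2+|w'|^2+2\sigma(w,w')$. So \eqref{eq:Heisenberg} gives
\[ \partial_e^2K^*(z)+\partial_{ie}^2K^*(z)\le\max_{w,w'}\big[2e\cdot(w-iw')-|w-iw'|^2\big]=|e|^2 . \]
This means that $(\partial_e^2+\partial_{ie}^2)\psi\ge0$. A general $L$ is the decreasing limit of its radial mollifications. The corresponding conjugates increase to $K^*$, so $\psi$ is a decreasing limit of psh functions. The claim is proved.

Let $F$ be given by Lemma \ref{l:Entire}. With $B_v(z)=K(v)+K^*(z)-v\cdot z\ge0$, we have
\[ I(v):=e^{|v|^2-2L(v)}\int|F(z)|^2e^{-\frac12|z-2v|^2}\,dz=\int|F(z)|^2e^{-2\psi(z)}e^{-2B_v(z)}\,dz . \]
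Let $M=2+|v|+\max_{|w-v|\le1}|L(w)|$. For a unit vector $e$ we have $K(v+e)-K(v)\le2M$, and hence $K(v+e/M)-K(v)\le2$ by convexity. Testing the supremum defining $K^*(z)$ at the points $v+e/M$ gives
\[ B_v(z)\ge\frac{|z|}M-2 . \]
Therefore $I(v)\lesssim\int(1+|z|)^{2N}e^{-2|z|/M}dz\lesssim M^{2N+2d}$.

Next, let $z_v$ be a subgradient of $K$ at $v$. Then $B_v$ attains its minimum $0$ at $z_v$. Thus $|z_v|\le2M$ and $B_v(z)\le\frac12|z-z_v|^2$. Integrating over $B(z_v,1+\sqrt d)$ only, we get $I(v)\gtrsim M^{-N}$.

Since $0<I(0)<\infty$, the function $F$ is the Bargmann transform of a nonzero $f\in L^2(\R^d)$. By \eqref{eq:Moments}, $\Lambda_f(v)-L(v)=\frac12\log I(v)=O(\log M)$.
\end{proof}

\subsection{Proofs of Theorem \ref{t:General} and its corollaries}

\begin{proof}[Proof of Theorem \ref{t:General}]
Assume $(i)$. By Lemma \ref{l:Moments}, $\Lambda_f$ is finite everywhere, so it is a Heisenberg function. We apply \eqref{eq:Submean} to $v$ and to a reflection of $v$. This gives $|\E(v)|\le\int_\T\Lambda_f(v)-\Lambda_f(0)$, and $(ii)$ follows. If $\Omega$ is homogeneous of degree $2$, we remove the logarithm by multiplying $v$ by large numbers.

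Assume $(ii)$. The envelope $L$ of $\Omega+C\log(2+|\cdot|)$ satisfies $L(0)\ge0$. By Proposition \ref{p:Envelope} it is a Heisenberg function, and it has polynomial growth. Theorem \ref{t:Structure}$(ii)$ gives $(i)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Wigner}]
It suffices to show that the bound on $Wf$ is equivalent, up to the value of $N$, to \eqref{eq:General} with $\Omega=\frac12\|\cdot\|_*^2$. Recall that $|Vf|^2=Wf*\pi^{-d}e^{-|\cdot|^2}$. If $Wf$ satisfies the bound, then \eqref{eq:Moments} gives
\[ e^{2\Lambda_f(v)}=\int Wf(z)e^{2v\cdot z}\,dz\lesssim(1+|v|)^{N+2d}e^{\|v\|_*^2}. \]

Conversely, for $z=(x,\xi)$ we have $\pi^dWf(z)=(\Pi f,f)_{L^2}$, where $\Pi f(s)=e^{2i\ev{s-x}\xi}f(2x-s)$. The unitary involution $\Pi$ conjugates $T=R(v)-v\cdot z$ to $-T$. Hence
\[ \pi^d|Wf(z)|=|(\Pi e^Tf,e^Tf)_{L^2}|\le e^{2\Lambda_f(v)-2v\cdot z}. \]
It remains to choose $v$ with $\|v\|_*=\|z\|$ and $v\cdot z=\|z\|^2$.
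\end{proof}

\begin{proof}[Proof of Corollary \ref{c:Hermite}]
Let $f\ne0$ satisfy \eqref{eq:General}, and put $\kappa_f=\limsup_{|v|\to\infty}2\Lambda_f(v)/|v|^2$. The Heisenberg functions $s^{-2}\Lambda_f(s\,\cdot)$, $s\ge1$, are convex and locally uniformly bounded. They thus form a precompact family for locally uniform convergence. Each limit point as $s\to\infty$ is a Heisenberg function below $\Omega$, hence below $\Omega^\flat$. So $\kappa_f\le\kappa$. Equality holds for the function obtained from Theorem \ref{t:Structure}$(ii)$ with $L=\Omega^\flat$.

For $k>0$, formula \eqref{eq:Moments} gives
\[ \int e^{2\Lambda_f(v)-k|v|^2}\,dv=c_k\int|F(z)|^2e^{-\frac{k-1}{2(k+1)}|z|^2}\,dz,\qquad c_k>0 . \]
The left side is finite if $k>\kappa_f$. It is infinite if $k<\kappa_f$, because by convexity the mean of $e^{2\Lambda_f}$ over a unit ball is at least its value at the center. The right side is infinite for $k\le1$, so $\kappa_f\ge1$. For $k>1$, by \eqref{eq:Bargmann}, it is a positive multiple of
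\[ \sum_\alpha|(f,h_\alpha)_{L^2}|^2\Big(\frac{k+1}{k-1}\Big)^{|\alpha|}. \]
Hence $\limsup|(f,h_\alpha)_{L^2}|^{2/|\alpha|}=(\kappa_f-1)/(\kappa_f+1)$.
\end{proof}

\subsection{Proofs of Theorems \ref{t:Threshold} and \ref{t:Norms}}

\begin{proof}[Proof of Theorem \ref{t:Threshold}]
$(i)$ Let $f\ne0$ satisfy \eqref{eq:Decay}, and let $0<\theta<1$. After a dilation, which preserves $ab$, we may assume that $\theta b=1$. Put $t=\theta a=\theta^2ab$. Young's inequality gives $\ev\eta x\le\theta\Phi^*(\eta/t)+\theta\Phi(ax)$, and $e^{-(1-\theta)\Phi(a\,\cdot)}$ belongs to $L^2$. Hence $\Lambda_f(\eta,0)\le\Phi^*(\eta/t)+C$. In the same way, $\Lambda_f(0,y)\le\Psi^*(y)+C$.

By Lemma \ref{l:Moments} and Theorem \ref{t:Structure}$(i)$, $\Lambda_f-C$ is a Heisenberg function below $\Omega_t$. Lemma \ref{l:Pairs} gives $t\le\tau$. Letting $\theta\to1$, we get $ab\le\tau$.

$(ii)$ Choose $t$ for which \eqref{eq:Hilbert} holds and $0<\theta<1$ such that $ab<\theta^2t$. By Lemma \ref{l:Pairs}, $L=\Omega_t^\flat$ is a Heisenberg function that is bounded below. Convexity gives
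\[ L(w)\le\theta\Phi^*(\eta/t)+C\qquad\text{whenever }|w-(\theta\eta,0)|\le2 . \]
Let $f$ be given by Theorem \ref{t:Structure}$(ii)$. Since $\Phi^*$ grows faster than linearly,
\[ \max_{|y|\le1}\Lambda_f(\theta\eta,y)\le\theta\Phi^*(\eta/t)+C'\log\big(2+|\eta|+\Phi^*(\eta/t)\big)\le\Phi^*(\eta/t)+C''. \]
We apply Lemma \ref{l:Pointwise} with $r=1$ and minimize over $\eta$. This gives $|f(x)|\lesssim e^{-\Phi(\theta tx)}$. Similarly, $|\widehat f(\xi)|\lesssim e^{-\Psi(\theta\xi)}$.

A dilate of $f$ therefore satisfies \eqref{eq:Decay} with some parameters $a'>a$ and $b'>b$. By convexity of the weights, all its time-frequency shifts satisfy \eqref{eq:Decay} with $a$ and $b$. The time-frequency shifts of a nonzero function span a dense subspace of $L^2(\R^d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Norms}]
Let $\Phi,\Psi$ be as in Lemma \ref{l:Power}, so that $\tau=1/\h_p(X,Y)$. The polynomial factors in \eqref{eq:Norms} can be absorbed by decreasing $a$ and $b$ slightly. So the condition $ab\le\tau$ is necessary, by Theorem \ref{t:Threshold}.

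Let $\Omega(\eta,0)=\Phi^*(\eta/a)$, $\Omega(0,y)=\Psi^*(y/b)$, and $\Omega=\infty$ elsewhere. We check that, up to the value of $N$, the bounds \eqref{eq:Norms} are equivalent to \eqref{eq:General}. The function $\ev\eta x-\Phi(ax)$ is at most $\Phi^*(\eta/a)$ everywhere, and at most $-\frac12\Phi(ax)$ outside a ball of radius $C|\eta|^{q-1}$. Together with the analogous estimate for $\Psi$, this shows that \eqref{eq:Norms} implies \eqref{eq:General}.

Conversely, under \eqref{eq:General} the function $\Lambda_f$ is convex and of polynomial growth. Its Lipschitz constant on $B(v,1)$ is thus $O((2+|v|)^m)$ for some $m$. Lemma \ref{l:Pointwise} with $r=(2+|\eta|)^{-m}$ gives
\[ |f(x)|\lesssim(1+|\eta|)^{N'}e^{\Phi^*(\eta/a)-\ev\eta x}. \]
The exponent attains its minimum $-\Phi(ax)$ at a point with $|\eta|\lesssim|x|^{p-1}$. The same argument applies to $\widehat f$, and \eqref{eq:Norms} follows.

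Now suppose that $ab\le\tau$. We may assume $b=1$, so that $\Omega=\Omega_a$. By Lemma \ref{l:Power}, $\Omega^\flat(0)=0$. Hence $\Omega^\flat$ is a Heisenberg function of polynomial growth, and Theorem \ref{t:Structure}$(ii)$ provides a nonzero solution of \eqref{eq:General}.
\end{proof}

\subsection{Proof of Proposition \ref{p:Nonconvex}}

Here we apply Poletsky's theorem directly to the entire extension of $f$. We use that, for every psh function $u\not\equiv-\infty$ on $\C^d$, there is an entire $F\ne0$ with
\begin{equation}\label{eq:Bombieri}
\int|F|^2e^{-2u}(1+|z|^2)^{-3d}<\infty;
\end{equation}
see \cite[Section 4.4]{H-book}. Note also that, for $0<\theta<1$,
\begin{equation}\label{eq:omega}
\omega(\theta(r+s))\le\omega(r)+\omega\Big(\frac{\theta s}{1-\theta}\Big),\qquad r,s\ge0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:Nonconvex}]
Let $f\ne0$ satisfy \eqref{eq:Decay}, with $0<\theta<1$ and $\theta b=1$ as before. By Fourier inversion, $f$ is entire and $|f(x+iy)|\lesssim e^{\Psi^*(y)}$. The function
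\[ u(z)=\log\max\{|f(z+s)|\mid s\in\R^d,\ |s|\le1\} \]
is finite, continuous, and psh. It satisfies $u(x+iy)\le\Psi^*(y)+C$ and, by \eqref{eq:omega}, $u(x)\le-\Phi(\theta ax)+C$. For a step function $y$, compose $u$ with the holomorphic extension of $-Hy+iy$ to the disc. The result is subharmonic and bounded above, so $u(i\int_\T y)\le\int_\T u(-Hy+iy)$. For $|\int_\T y|\le1$, this gives \eqref{eq:Hilbert} with $t=\theta a=\theta^2ab$. Hence $ab\le\tau$.

Conversely, suppose that \eqref{eq:Hilbert} holds for some $t>0$ whenever $|\int_\T y|\le1$. For $0<\theta<1$, consider the upper semicontinuous function
\[ U(x+iy)=\Psi^*(y)-\Phi(\theta tx)\mathbf 1_{\{|y|<1\}} . \]
An analytic disc $g$ with $g(0)=0$ has boundary values $-Hy+iy$, where $y$ is real analytic with mean zero. Write $y=y_0+y_1$, with $y_0=y\mathbf 1_{\{|y|<1\}}$. Then $|\int_\T y_1|<1$, and $y_1$ is a.e.\ a uniform limit of step functions that vanish on $\{|y|<1\}$. By Fatou's lemma, \eqref{eq:Hilbert} holds for $y_1$. So \eqref{eq:omega} gives
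\[ \int_\T U\circ g\ge-C-\int_\T\omega\Big(\frac{\theta t|Hy_0|}{1-\theta}\Big)\ge-C'. \]
The last constant is independent of $g$ by the M.~Riesz theorem, since $|y_0|\le1$.

Poletsky's theorem now gives a psh function $u\le U$ with $u(0)>-\infty$. Take $F\neq0$ as in \eqref{eq:Bombieri}. By the mean value inequality,
\[ |F(z)|\lesssim(1+|z|)^{3d}\exp\Big[\sup_{B(z,1/2)}U\Big]. \]
Let $f=FG$, where $0\ne\widehat G\in C_c^\infty(\R^d)$. Then $f\ne0$ and
\[ |f(x)|\lesssim e^{-\Phi(\theta^2tx)},\qquad|f(x+iy)|\lesssim(1+|x|)^{-d-1}e^{\Psi^*(y/\theta)} . \]
Shifting the contour of integration gives $|\widehat f(\xi)|\lesssim e^{-\Psi(\theta\xi)}$. If $ab<\theta^3t$, density follows as in the proof of Theorem \ref{t:Threshold}, with \eqref{eq:omega} replacing the convexity of $\Phi$.
\end{proof}

\section{Sharp uncertainty principles for non-Euclidean norms}\label{sec:Norms}

We now turn to Theorem \ref{t:Geometry}. Its last part rests on the following result, which requires no convexity. It says that a Gaussian can be beaten unless its two bounds are attained in a common direction.

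\begin{proposition}\label{p:Perturb}
Let $\Phi,\Psi:\R^d\to\R$ be continuous, even, and homogeneous of degree $2$. Suppose that
\[ \Phi(e)\le\tfrac12,\qquad\Psi(e)\le\tfrac12,\qquad\Phi(e)+\Psi(e)<1\qquad\text{whenever }|e|=1 . \]
Then there exist $\delta>0$ and a nonzero $f\in L^2(\R^d)$ such that
\[ |f(x)|\lesssim e^{-\Phi(x)-\delta|x|^2}\quad\text{and}\quad|\widehat f(\xi)|\lesssim e^{-\Psi(\xi)-\delta|\xi|^2}. \]
\end{proposition}

Uncertainty principles for indefinite quadratic forms were studied by Bonami and Demange \cite{BD,Dem}. Taking $\Phi(x)=\frac12|x_1^2-x_2^2|$ and $\Psi(\xi)=|\xi_1\xi_2|$, we see that Gaussians do not decide the existence of solutions in that setting either.

\begin{corollary}\label{c:Indefinite}
For some $a>1$, there is a nonzero $f\in L^2(\R^2)$ with
\[ |f(x)|\lesssim e^{-\frac a2|x_1^2-x_2^2|}\quad\text{and}\quad|\widehat f(\xi)|\lesssim e^{-a|\xi_1\xi_2|}. \]
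\end{corollary}

\begin{remark}\label{r:Gauss}
Let $A,B$ be real symmetric matrices with $A$ positive definite. Then $\re(A+iB)^{-1}=(A+BA^{-1}B)^{-1}\le A^{-1}$. So if the Gaussian $e^{-\frac12\ev{(A+iB)x}x}$ satisfies bounds of the form \eqref{eq:Decay}, then so does $e^{-\frac12\ev{Ax}x}$.

For $p=2$ and $X=Y$, the latter satisfies \eqref{eq:Norms} if and only if
\[ a\|x\|_X\le\ev{Ax}x^{1/2}\le b^{-1}\|x\|_X,\qquad x\in\R^d. \]
Such an $A$ exists exactly when $ab\,\gamma(X)\le1$. In Corollary \ref{c:Indefinite}, a Gaussian solution would have $\det A\ge a^2$ and $\det A^{-1}\ge a^2$, which is impossible for $a>1$.
\end{remark}

\subsection{Proof of Proposition \ref{p:Perturb}}

The main step is the next lemma. The device of adding a large multiple of the norm of an imaginary part is familiar from Beurling--Malliavin theory; compare \cite{Cohen}.

\begin{lemma}\label{l:Separate}
Let $K_1,K_2$ be disjoint symmetric compact subsets of the unit sphere of $\R^d$. There is a psh function $u\in C^1(\C^d)$, positively homogeneous of degree $2$ and with Lipschitz gradient, such that $u<0$ on $K_1\cup iK_2$.
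\end{lemma}

\begin{proof}
By the Weierstrass theorem, some even real polynomial $P$ is negative on $K_1$ and positive on $K_2$. Multiplying its terms by powers of $Q(z)=\ev zz$, we make it homogeneous of some degree $2m\ge2$. Choose a smooth function $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,1]$. For $z\ne0$, put
\[ u_0(z)=\chi\Big(\frac{|Q(z)|^2}{|z|^4}\Big)\re\frac{P(z)}{Q(z)^{m-1}},\qquad u_1(z)=|\im(z\otimes z)|, \]
where the last norm is the Hilbert--Schmidt norm. Both functions are positively homogeneous of degree $2$. For a real unit vector $e$, we have $u_0(e)=P(e)$, $u_0(ie)=-P(e)$, and $u_1(e)=u_1(ie)=0$.

The function $u_1$ is psh, being a convex function of a holomorphic map. We claim that it is smooth and strictly psh where $|Q(z)|<|z|^2$. At such a point $z$ and $\bar z$ are linearly independent, so $\im(z\otimes z)\ne0$. The Hessian of a Euclidean norm degenerates only in the radial direction. Hence, if the Levi form of $u_1$ vanishes in a direction $\zeta$, then
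\[ z\otimes\zeta+\zeta\otimes z=c\,(z\otimes z-\bar z\otimes\bar z)\qquad\text{for some }c\in\C. \]
Apply $\ell\otimes\ell$, where $\ell$ is a linear form with $\ell(z)=0$ and $\ell(\bar z)=1$. We get $c=0$, and then $\zeta=0$. This proves the claim.

The function $u_0$ is smooth on $\C^d\setminus\{0\}$ and pluriharmonic where $|Q(z)|^2>\frac12|z|^4$. On the compact set $\{|z|=1,\ |Q(z)|^2\le\frac12\}$, the Levi form of $u_1$ is bounded below by a positive constant. So $u_0+Cu_1$ is psh on $\C^d\setminus\{0\}$ for large $C$. It extends continuously to the origin, and is thus psh on $\C^d$. It is negative on $K_1\cup iK_2$.

Finally, average its compositions with unitary maps against a smooth probability density concentrated near the identity. The result keeps these properties and is smooth off the origin. By homogeneity, its gradient is Lipschitz.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:Perturb}]
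Let $K_1$ and $K_2$ be the subsets of the unit sphere where $\Phi=\frac12$ and $\Psi=\frac12$, respectively. They are disjoint. Take $u$ from Lemma \ref{l:Separate}, and let $M>0$ be a Lipschitz constant for $\nabla u$. For $0<\varepsilon\le1/(8M)$, Lemma \ref{l:Entire} gives an entire $F\ne0$ with $|F(z)|\lesssim(1+|z|)^Ne^{\varepsilon u(z)}$.

With $\rho=|z-2v|$, we have $u(z)\le4u(v)+2M|v|\rho+\frac12M\rho^2$. Therefore
\[ 2\varepsilon u(z)-\tfrac12\rho^2\le8\varepsilon u(v)+32\varepsilon^2M^2|v|^2-\tfrac14\rho^2 . \]
The case $v=0$ shows that $F$ is the Bargmann transform of a nonzero $f\in L^2(\R^d)$. By \eqref{eq:Moments},
\[ \Lambda_f(v)\le\tfrac12|v|^2+4\varepsilon u(v)+16\varepsilon^2M^2|v|^2+O(\log(2+|v|)). \]
Lemma \ref{l:Pointwise}, with $r=1$, $\eta=x$, and $y=\xi$, now yields
\begin{align*}
\log|f(x)|&\le-\tfrac12|x|^2+4\varepsilon u(x)+16\varepsilon^2M^2|x|^2+O(1+|x|),\\
\log|\widehat f(\xi)|&\le-\tfrac12|\xi|^2+4\varepsilon u(i\xi)+16\varepsilon^2M^2|\xi|^2+O(1+|\xi|).
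\end{align*}
For some $c>0$, we have $u\le-c$ on a neighborhood of $K_1$ in the real unit sphere, and $\Phi\le\frac12-c$ on the rest of that sphere. So $\Phi-\frac12+4\varepsilon u+16\varepsilon^2M^2$ has a negative maximum on the sphere when $\varepsilon$ is small. The same holds for $\Psi$ and $u(i\,\cdot)$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:Geometry}}

Exchanging $f$ and $\widehat f$ in Theorem \ref{t:Norms} shows that
\begin{equation}\label{eq:Dual}
\h_p(X)=\h_q(X^*).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:Geometry}$(i)$ and $(ii)$]
By the theorems of Burkholder \cite{Bur} and Bourgain \cite{Bou}, a Banach space $Z$ has the UMD property if and only if $H$ is bounded on $L^p(\T;Z)$. Step functions are dense in that space and have finite-dimensional range. So $(i)$ follows from \eqref{eq:Compare}.

For $(ii)$, we may assume by \eqref{eq:Dual} that $p\le r\le2$. Theorem \ref{t:Norms} and \eqref{eq:Morgan} give $\h_p(\R)=1/\mathfrak m_p$. Functions with values in a line show that $\h_p(\ell^r_d)\ge\h_p(\R)$. On the other hand, $\ell^r_d$ embeds isometrically into an $L^p$ space; for $r>p$, one uses independent symmetric $r$-stable variables. Applying the scalar inequality at each point of the underlying measure space and integrating, we get $\h_p(\ell^r_d)\le\h_p(\R)$.
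\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Geometry}$(iii)$]
The equality is \eqref{eq:Dual}. We write $\|\cdot\|$ for the norm of $\ell^\infty_d$, and we fix $\lambda>1$.

\emph{Upper bound.} Let $y$ be a step function and $x=Hy$. Compose the holomorphic extension of $y+ix$ with planar Brownian motion, started at $0$ and stopped on $\T$. This gives a martingale $y_s+ix_s$ with $x_0=0$, whose terminal value we again denote by $y+ix$. Put $x^*=\sup_s\|x_s\|$, $y^*=\sup_s\|y_s\|$, and $T=1+\frac2\pi\lambda\log d$.

Each coordinate of this martingale is a time-changed planar Brownian motion. The probability that such a motion travels a distance $D$ along a strip of width $2\rho$ without leaving it is at most $Ce^{-\pi D/(2\rho)}$, with an absolute constant $C$. We use this with $D=(T-1)\rho$, starting from the first time that a given coordinate of $x_s$ has modulus $\rho$. Summing over the coordinates gives
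\[ \mathbb P\big(y^*<\rho,\ \|x\|>T\rho\big)\le Cd^{1-\lambda}\,\mathbb P(x^*\ge\rho),\qquad\rho>0. \]
We integrate against $2\rho\,d\rho$ and use Doob's $L^2$ inequality to obtain
\begin{equation}\label{eq:GoodLambda}
\Ex\big(\|x\|^2-T^2(y^*)^2\big)_+\le\varepsilon_d\,\Ex\|x\|^2,\qquad\varepsilon_d=4Cd^{1-\lambda}T^2\to0 .
\end{equation}
Once $\varepsilon_d\le\frac12$, this implies $\Ex\|x\|^2\le2T^2\Ex(y^*)^2\le8T^2\Ex\|y\|^2$.

Doob's maximal inequality also gives $\Ex(y^*)^2\le2\Ex[y^*\|y\|]$. Hence
\[ \Ex\big[(y^*)^2\mathbf 1_{\{y=0\}}\big]\le\Ex(y^*-\|y\|)^2\le\Ex\|y\|^2 . \]
Using \eqref{eq:GoodLambda} once more, we get $\Ex[\|x\|^2\mathbf 1_{\{y=0\}}]\le T^2(1+8\varepsilon_d)\Ex\|y\|^2$. Thus $\limsup_d\h_2(\ell^\infty_d)/\log d\le2\lambda/\pi$, and we let $\lambda\to1$.

\emph{Lower bound.} Let $t=1/\h_2(\ell^\infty_d)$ and $L=\Omega_t^\flat$, for the weights of Lemma \ref{l:Power}. Then $L$ is a Heisenberg function, homogeneous of degree $2$, with
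\[ L(0)=0,\qquad L(\eta,0)\le\frac{\|\eta\|_{\ell^1}^2}{2t^2},\qquad L(0,y)\le\frac{\|y\|^2}2 . \]
Fix $n\ge1$ and let $d\ge2n$. Put $m=\lfloor d/n\rfloor$ and $\ell=\frac2\pi\log\cot\frac\pi{4m}$. For $0\le k\le n$, let $M_k$ be the maximum of $L(0,y)$ over the vectors with $\|y\|\le1$ that are supported in the first $km$ coordinates. Then $M_0=0$ and $M_n\le\frac12$.

For $k<n$, let $y_0$ be a maximizer for $M_k$, and consider the step function
\[ y(s)=y_0+\sum_{j=1}^m\sgn\sin\Big(s-\frac{\pi j}m\Big)\,e_{km+j}. \]
Let $\beta>0$. We put $\eta=\beta e_{km+j}$ on the arc $|s-\frac{\pi j}m|<\frac\pi{2m}$, and $\eta=-\beta e_{km+j}$ on the opposite arc. These $2m$ arcs cover $\T$ up to a finite set, and $(\eta,y)$ has mean $(0,y_0)$. The Hilbert transform of $\sgn\sin s$ is $-\frac2\pi\log|\cot(s/2)|$, so $\ev\eta{Hy}\le-\beta\ell$.

With $\mu=1-1/\lambda$, convexity and homogeneity give, at each point of $\T$,
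\[ L(\eta,y)\le\lambda^{-1}L(0,\lambda y)+\mu L(\eta/\mu,0)\le\lambda M_{k+1}+\frac{\beta^2}{2t^2\mu}. \]
We insert this into \eqref{eq:Submean} and choose $\beta=t^2\mu\ell$. The result is $M_k\le\lambda M_{k+1}-\frac12t^2\ell^2\mu$. By iteration,
\[ 0=M_0\le\frac{\lambda^n}2-\frac{t^2\ell^2}2\cdot\frac{\lambda^n-1}\lambda,\qquad\text{that is,}\qquad\h_2(\ell^\infty_d)^2\ge\frac{1-\lambda^{-n}}\lambda\,\ell^2 . \]
For fixed $n$, we have $\ell\sim\frac2\pi\log d$. It remains to let $d\to\infty$, then $n\to\infty$, and finally $\lambda\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Geometry}$(iv)$]
Suppose that $\h_2(X)\le1$. By Theorem \ref{t:Norms}, some $f\ne0$ satisfies \eqref{eq:Norms} with $p=2$, $Y=X$, and $a=b=1$. Since $|\ev x\xi|\le\frac12\|x\|_X^2+\frac12\|\xi\|_{X^*}^2$, Theorem \ref{t:BDJ} shows that $f(x)=P(x)e^{-\frac12\ev{Ax}x}$. The bounds \eqref{eq:Norms} then force
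\[ \|x\|_X^2\le\ev{Ax}x\quad\text{and}\quad\|\xi\|_{X^*}^2\le\ev{A^{-1}\xi}\xi . \]
By duality, the second inequality is the reverse of the first. So $X$ is a Hilbert space, contrary to our assumption.

For the other inequality, let $\gamma=\gamma(X)>1$. After a linear change of variables, $|x|\le\|x\|_X\le\gamma|x|$. The functions $\Phi(x)=\|x\|_X^2/(2\gamma^2)$ and $\Psi(\xi)=\frac12\|\xi\|_{X^*}^2$ are at most $\frac12$ on the unit sphere.

Suppose that $|e|=1$ and $\Psi(e)=\frac12$. There is then an $x$ with $\|x\|_X=1$ and $\ev xe=1$. As $|x|\le1$, we must have $x=e$, and so $\Phi(e)=1/(2\gamma^2)<\frac12$. Proposition \ref{p:Perturb} therefore applies. It provides a nonzero solution of \eqref{eq:Norms} with $a>1/\gamma$ and $b>1$. By Theorem \ref{t:Norms}, $\h_2(X)<\gamma$.
\end{proof}

\end{document}
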